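\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ze}{\zeta}
\newcommand{\Om}{\Omega}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Regularity of continuous CR mappings]{Regularity of continuous CR mappings without pseudoconvexity or properness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every continuous CR mapping between $C^\infty$ smooth real hypersurfaces of finite D'Angelo type in $\C^n$ is $C^\infty$ smooth. The hypersurfaces need not be pseudoconvex or real analytic, and nothing is assumed about the fibres of the mapping. A non-constant mapping is shown to be finite and transversal at every point, and rigidity statements follow.
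\end{abstract}

\maketitle

\section{Introduction}

This article settles the regularity problem for continuous CR mappings between smooth hypersurfaces of finite type in $\C^n$, $n \ge 2$.

\begin{thm}\label{main}
Let $M, M' \subset \C^n$ be $C^\infty$ smooth real hypersurfaces of finite D'Angelo type, with $M$ connected. Then every continuous CR mapping $f : M \to M'$ is $C^\infty$ smooth. If $f$ is non-constant, it is CR transversal and of finite multiplicity at every point.
\end{thm}

Finite multiplicity at $p$ means that the Taylor series of the components of $f - f(p)$ generate an ideal of finite codimension. For real analytic hypersurfaces, continuous CR mappings extend holomorphically by the theorems of Huang \cite{Hu} in $\C^2$ and of Diederich--Pinchuk \cite{DP} in $\C^n$. These rest on analytic continuation along Segre varieties, which is not available for smooth hypersurfaces. In the smooth category, Pinchuk--Tsyganov \cite{PT} treated strongly pseudoconvex hypersurfaces. The scaling method then gave results for pseudoconvex hypersurfaces in $\C^2$ (\cite{CS}), for decoupled ones (\cite{G}) and, when $f$ is Lipschitz, for convex ones (\cite{CGS}). Our starting point is the theorem of Balakumar--Verma \cite{BV}. There $f$ is Lipschitz, both hypersurfaces are pseudoconvex, $M$ is $h$-extendible, and $M'$ has Levi corank at most one and a plurisubharmonic defining function. Theorem \ref{main} shows that all these hypotheses can be dropped. Together with \cite{BR1}, it also contains the theorem of Diederich--Pinchuk.

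The scaling arguments aim at the hypothesis of the following theorem of Bell--Catlin \cite{BC2}: {\it a continuous CR mapping between smooth pseudoconvex hypersurfaces of finite type in $\C^n$ is smooth near any point whose fibre is compact.} Without pseudoconvexity, both the control of the fibres and this theorem have to be replaced. The first task is carried out by the next result.

\begin{thm}\label{proper}
Let $f$ be as in theorem \ref{main} and non-constant, let $p \in M$ and $p' = f(p)$. Then $f$ extends to a proper holomorphic mapping $\Om \to \Om'$ between one-sided neighbourhoods of $p$ and $p'$, and $p$ is the only point of $\ov\Om$ over $p'$. The mapping and its inverse correspondence are H\"older continuous up to the boundary near $p$ and $p'$.
\end{thm}

Plurisubharmonic peak functions cannot be used here. In their place we use the Poincar\'e metric of the curves $f^{-1}(\text{complex line})$, and this makes $f$ H\"older continuous. Next, rather than scaling $f$, we scale the reciprocal of its transversal derivative, which is a single function. It almost satisfies a {\it linear} system that depends only on $M$, and the solutions of the limiting system are polynomials. In this way we obtain, at every point of $M$, a nontangential Taylor expansion for the composition of $f$ with the formal Segre map of $M'$. Comparing the expansions at nearby points shows that the fibres are countable, and theorem \ref{proper} follows.

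To deduce theorem \ref{main}, we show that the jets of the Segre varieties of $M$ extend almost holomorphically along the same curves. This is in the spirit of the reflection identities of \cite{BJT} and of Lempert's stationary discs \cite{L}. From these jets we build cut-off functions that commute with Bell's integration by parts \cite{Be}, and they take over the role of subelliptic estimates. A division argument as in \cite{BC1} and \cite{DF} ends the proof. The theorem of Bell--Catlin is used only when the target is strongly pseudoconvex.

\begin{cor}\label{rigid}
Let $f$ be as in theorem \ref{proper}. If $M$ is Levi nondegenerate at $p$, or if $f$ is injective near $p$, then $f$ is a smooth CR diffeomorphism near $p$. In particular, $f$ sends strongly pseudoconvex points to strongly pseudoconvex points.
\end{cor}

\section{Proof of theorem \ref{proper}}

Smooth means $C^\infty$, flat means vanishing to infinite order, and $c, C$ are positive constants that may change from line to line. Write $z = (z_*, z_n)$ and $x = \Re z_n$, and let $w$ be the variable in the target. We may assume that $p = p' = 0$ and that $M, M'$ are defined by
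\[
r = \varphi(z_*, x) - \Im z_n, \qquad r' = \varphi'(w_*, \Re w_n) - \Im w_n,
\]
where $\varphi, \varphi'$ vanish to second order at $0$. Put $r_j = \pa r/\pa z_j$ and $L_j = \pa/\pa z_j - (r_j/r_n)\pa/\pa z_n$ for $j < n$. These fields commute. Let $\la, \la'$ be the Levi determinants, that is, the determinants of the bordered complex Hessians of $r, r'$.

Tr\'epreau's theorem \cite{Tr} says that if a hypersurface contains no complex hypersurface through $p$, then one of its sides has two properties. Continuous CR functions near $p$ extend holomorphically to that side. Functions holomorphic on the opposite side in a neighbourhood $U$ of $p$ extend to a full neighbourhood of $p$ that depends only on $U$. So we may assume that $f$ is holomorphic on $D = \{r < 0\}$ near $0$ and continuous up to $M$. By boundary uniqueness, $f$ is nowhere locally constant. Put
\[
d = \dist(\cdot, M), \qquad u = \det Df, \qquad \rho = r' \circ f.
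\]
Where $f$ is smooth up to $M$ we have $\rho = ar$ with $a$ real, and on $M$
\begin{equation}\label{basic}
\pa r'(f)\, Df = a\, \pa r, \qquad |u|^2 \la'(f) = a^{n+1} \la .
\end{equation}
CR transversality means that $a \ne 0$.

\subsection{Consequences of finite type}
The results here apply to $M'$ as well as to $M$.

\begin{lem}\label{disc}
{\rm (a)} There are $c > 0$ and a neighbourhood $U$ of $0$ such that $|g'(0)| \ls \sup |r \circ g|^c$ for all holomorphic maps $g$ from the unit disc into $U$.

{\rm (b)} The function $\la|_M$ is not flat at $0$.
\end{lem}

\begin{proof}
We adapt D'Angelo's proof that finite type is an open condition. Let the integer $k_0$ bound the type at $0$, let $k = k_0^n$, and let $P_0$ be the Taylor polynomial of $r$ of degree $2k$. A real polynomial $P$ of degree at most $2k$ can be written as $P(0) + 2\Re H + |F|^2 - |G|^2$, where $H, F, G$ are holomorphic, vanish at $0$ and depend continuously on $P$. For a unitary matrix $T$ let $I(P, T)$ be the ideal $(H, F - TG)$. Curves have order of contact at most $k_0$ with $I(P_0, T)$, so this ideal has codimension at most $k$ by \cite[Theorem 2.7]{D}. By semicontinuity and compactness, $I(P, T)$ contains all monomials of degree $k$, for every $T$ and every $P$ in a closed ball about $P_0$.

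Suppose that $\ga(0) = 0$ and that the $2k$-jet of $P \circ \ga$ vanishes. Comparing coefficients gives a $T$ such that $I(P, T)$ vanishes to order $k + 1$ along $\ga$, and hence $\ga'(0) = 0$. By \L ojasiewicz's inequality,
\begin{equation}\label{loj}
|\ga'(0)|^C \ls |j^{2k}_0 (P \circ \ga)|
\end{equation}
for these $P$ and for curves $\ga$ through $0$ with bounded $2k$-jet. Take for $P$ the jet of $r$ at $g(0)$. By interpolation, $|j^{2k}_0(r \circ g)| \ls \sup |r \circ g|^{1/(2k+1)}$, and (a) follows.

Suppose that $\la$ is flat. Take a minor of the Levi matrix, possibly empty, that is not flat and has the largest size with this property. Choose a smooth curve $q(s) \in M$, $q(0) = 0$, on which it has finite order. The Taylor series of $r$ at $q(s)$ defines a formal hypersurface over the field $\mathbb R((s))$, whose Levi form has constant rank less than $n - 1$. The Levi kernel is involutive and invariant under the complex structure. By the formal Frobenius theorem, the hypersurface therefore contains a formal holomorphic curve $\sum_{j \ge 1} a_j(s) t^j$ with $a_1 \ne 0$. After replacing $t$ by $s^C t$, the first $2k$ coefficients are power series, and we realize them by smooth functions of $s$. Then the right side of \eqref{loj} is flat in $s$ and the left side is not, a contradiction.
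\end{proof}

For $q \in M$ near $0$, write the formal equation of $M$ at $q$ as
\[
z_n = Q_q(z_*, \ov z) = \sum_\be Q_{q,\be}(\ov z)\, (z_* - q_*)^\be/\be!,
\]
and let $\phi^q_\be(z)$ be the conjugate of $Q_{q,\be}(\ov z) - Q_{q,\be}(\ov q)$. We omit $q$ when $q = 0$. Note that
\begin{equation}\label{ess}
Q(z_*, \ov\ga) \ne Q(z_*, 0) \quad \text{for every non-constant formal curve $\ga$ through $0$}.
\end{equation}
Otherwise $r(z, \ov\ga)$ is a multiple of $r(z, 0)$. Putting $z = 0$ and conjugating gives $r(\ga, 0) = 0$, and then $r(\ga, \ov\ga) = 0$, contrary to finite type. So the $\phi_\be$ generate an ideal of finite codimension $K$. Fix finitely many indices, including $\be = 0$, for which they generate it. Let $\phi^q$ be the corresponding vector and $\phi^{q,l}$ its truncation at degree $l$.

The smooth function $\Theta_\be = L^\be z_n$ has Taylor series $\pa^\be_{z_*} Q_q$ on $M$ at $q$. By Taylor's formula,
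\begin{equation}\label{theta}
\theta^{q,l}_\be := \sum_{|\ga| \le l} \Theta_{\be + \ga}\, \frac{(q_* - z_*)^\ga}{\ga!} - \Theta_\be(q) = \ov{\phi^{q,l}_\be} + O(|z - q|^{l+1})
\end{equation}
on $M$, uniformly in $q$. Finally, fix $l \ge K$ and regard the coefficients of $\phi^{q,l}$ as parameters. By the preparation theorem, the quotient by the ideal $(\phi^{q,l})$ is generated by $K$ elements over the ring of the parameters. The Cayley--Hamilton theorem then gives monic polynomials $P_{q,j}$ of degree $K$ such that
\begin{equation}\label{roots}
|P_{q,j}(z_j - q_j)| \ls |\phi^{q,l}(z)|, \qquad 1 \le j \le n,
\end{equation}
for $z, q$ in a neighbourhood of $0$ that depends on $l$.

The next lemma is due to Baouendi--Rothschild \cite{BR2}; for the proof compare \cite{ES}.

\begin{lem}\label{hopf}
If $f$ is smooth near $0$ and $u$ is not flat there, then $a(0) \ne 0$ and $f$ has finite multiplicity at $0$.
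\end{lem}

\begin{proof}
Work in the ring of formal functions on $M$. By \eqref{basic} and Cramer's rule, $a$ divides $u$, and hence also $\ov u$. Let $b$ be an irreducible factor of $a$. Since $\ov L_j u = L_j \ov u = 0$, the ideal $(b)$ is stable under $L_j$ and $\ov L_j$. These fields and their commutators span the complexified tangent space, so $(b)$ is stable under all derivations, which is impossible. Thus $a(0) \ne 0$. A formal curve on which $f$ vanishes therefore lies in $M$, and so it is constant.
\end{proof}

\subsection{H\"older continuity of $f$}
For $z \in D$ let $R(z)$ be the largest $R \le 1$ such that the germ of $f$ at $z$ continues holomorphically to $B(z, R)$ with modulus less than $2 \sup |f|$. Then $R \ge d$ near $0$, and $R$ is $1$-Lipschitz along segments in $D$. It is a truncated boundary distance in a pseudoconvex Riemann domain, so $-\log R$ is plurisubharmonic by Oka's theorem. The following construction by translations is modelled on \cite{Ha}. It applies to any bounded holomorphic map in place of $f$.

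\begin{lem}\label{psh}
For values $\eta < 1$ arbitrarily close to $1$, there are a ball $U$ about $0$ and a continuous plurisuperharmonic function $\psi \approx R^\eta$ on $D \cap U$.
\end{lem}

\begin{proof}
Given a small $\ep$, choose $U$ so that $R(z + ise_n) \ge (1 - \ep)s$ for $z \in D \cap U$ and small $s$. The plurisubharmonic function
\[
v_{4s}(z) = \log \big( (1 - 2\ep)s / R(z + ise_n) \big)
\]
is at most $-\ep$. It is less than $-1$ where $R \ge 4s$, and at least $-4\ep$ where $R \le \ep s$. Let $s_k = (\ep/4)^k s_0$, and let $-\psi(z)$ be the maximum of $(4\ep)^k v_{s_k}(z)$ over $k = 0$ and all $k$ with $R(z) \le s_k$. Where $R = s_k$, the $k$-th function is strictly smaller than the preceding one. So $-\psi$ is continuous and plurisubharmonic, and $\psi \approx R^\eta$ with $\eta = \log(4\ep)/\log(\ep/4)$.
\end{proof}

\begin{prop}\label{holder}
There is $\al \in (0, 1)$ such that $|Df| \ls d^{\al - 1}$ near $0$, so that $f \in C^\al$ up to $M$. For every $\ep > 0$ there is a neighbourhood of $0$ in which $|\nabla \rho| \ls R^{-\ep}$, and hence $|\rho| \ls d^{1 - \ep}$.
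\end{prop}

\begin{proof}
For large $C_0$, each of the functions $y = \pm r' + C_0 r'^2$ is subharmonic in $w_n$ near $0$. Let $\eta, \psi$ and a small ball $U$ be as in lemma \ref{psh}, and let $c$ be as in lemma \ref{disc}(a). We claim that
\[
\dist(z, \pa U)^{4/c}\, \big( y(f(z)) - \ep_0 \big)\, \psi(z)^{-\eta}
\]
is bounded above on $D \cap U$, independently of $\ep_0 > 0$. This function is negative near $M$, so a positive supremum is attained at some $z_0$. Suppose that the maxima tend to infinity along a sequence of values of $\ep_0$. Then $\de = R(z_0) \to 0$, and the first two factors are at least $\de$ at $z_0$. Divide $y \circ f - \ep_0$ and $\psi$ by their values at $z_0$, and call the results $\hat y$ and $\hat\psi$. By maximality,
\begin{equation}\label{max}
\hat y \le (1 + o(1))\, \hat\psi^\eta \quad \text{on } D \cap B(z_0, \de^{c/2}).
\end{equation}

Define a holomorphic vector field $Y$ by $Yg = \det D(f_* + \ep_1 z_*, g)$. Since $Yz_n$ is a monic polynomial in $\ep_1$, we can choose $|\ep_1| = \de^2$ with $|Y(z_0)| \ge \de^{2n - 2}$. By Sard's theorem, $f_* + \ep_1 z_*$ takes a regular value $b$ at a point $z_1$ as close to $z_0$ as we like. Consider the smooth curve
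\[
Z = \{ z \in D \cap U : f_* + \ep_1 z_* = b, \ d < C_1 \de \}
\]
and its open subset $Z_0$ given by $1/2 < \hat\psi < 2$, $\hat y > 1/4$ and $|z - z_0| < \de^{c/2}$. On $Z_0$ we have $R \approx \de$, so $d < C_1\de/2$ if $C_1$ is large. Also $|Df| \ls 1/\de$ within distance $R/2$ of such points, and $y \circ f \ge \de/4$ on $Z_0$, so $d \gtrsim \de^2$ there. Thus $Z_0 \Subset Z$, and the flow of $Y$ from a point of $Z_0$ stays in $Z$ for complex times of modulus at most $\de^{n+2}$.

Let $|\cdot|_Z$ be the Poincar\'e metric. We have just shown that $|Y|_Z \le \de^{-C}$ on $Z_0$. Lemma \ref{disc}(a) gives $|\cdot|_Z \gtrsim \de^{-c}|\cdot|$, and in particular $|Y(z_1)|_Z \ge \de^C$. The Laplacian of $\log |Y|_Z$ is a positive constant multiple of the Poincar\'e area form. Replacing $y \circ f$ by $y(b, f_n)$ changes $\hat y$ on $Z$ by $O(\de)$ into a subharmonic function $\hat y_b$. Hence
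\[
\hat y_b - 1 - \eta(\hat\psi - 1) + C\de^c \log |Y|_Z - \de^{-c}|z - z_0|^2
\]
is subharmonic on $Z$ for a suitable $C$. It is $o(1)$ at $z_1$. By \eqref{max} and the strict concavity of $t^\eta$, it is below a fixed negative number on each part of $\pa Z_0$. This contradicts the maximum principle. The claim follows, and $|\rho| \ls R^{\eta^2}$ near $0$.

Now fix $z$ near $0$ with $R = R(z)$ small. The set $D \cap B(z, R/2)$ contains a ball of radius comparable to $R$, and $|\rho| \ls R^{\eta^2}$ on this set. By lemma \ref{disc}(a) for $M'$, we have $R|Df| \ls R^c$ on half of that ball. The continuation of $f$ satisfies $R|Df| \ls 1$ on $B(z, R/2)$. The mean value inequality for $\log |Df|$ therefore gives $|Df(z)| \ls R^{\al - 1} \le d^{\al - 1}$. Finally, interpolate between $|\rho| \ls R^{\eta^2}$ and $|\nabla^k \rho| \ls R^{-k}$ on $D \cap B(z, R/2)$. For $\eta$ close to $1$ and $k$ large, this gives $|\nabla\rho(z)| \ls R^{-\ep}$.
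\end{proof}

\subsection{Scaling the function $1/a$}
After a polynomial change of coordinates tangent to the identity, $\varphi = P(z_*, \ov z_*) + \cdots$. Here $P$ is homogeneous of some degree $m \ge 2$ and not pluriharmonic, and the dots have higher weight for the dilations $\pi_\tau(z) = (\tau z_*, \tau^m z_n)$. The hypersurfaces $M_\tau = \pi_\tau^{-1}(M)$ converge smoothly, at the rate $O(\tau)$, to $M_0 = \{\Im z_n = P\}$. We use $(z_*, x)$ as coordinates on all of them. By lemma \ref{disc}(b), $\la \circ \pi_\tau = \tau^{k_0}(\la_0 + O(\tau))$ for some $k_0$ and some polynomial $\la_0 \ne 0$.

Let $B$ be a ball in $(z_*, x)$-space on whose closure neither $\la_0$ nor the Levi form of $M_0$ vanishes. We call $\bigcup_{0 < \tau < \tau_0} \pi_\tau(\ov B) \subset M$ a {\it regular cone} at $0$ if, near each of its points, $f$ is smooth up to $M$ and $u \ne 0$. In this subsection we assume that a regular cone is given. Functions on it are regarded, through $\pi_\tau$, as families of functions on $B \subset M_\tau$. We write $\|\cdot\|$ for their $C^\al$ norm on an arbitrary fixed compact subset of $B$. For example, $\|f\| \ls \tau^\al$.

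Reversing the sign of $w_n$ if necessary, we assume $a > 0$ on the cone. The columns $X_j$ of $(Df)^{-1}$ are CR, and by \eqref{basic}
\begin{equation}\label{zeta}
\ze_j := \pa r \cdot X_j = r'_j(f)/a, \qquad v := -2i\ze_n = e/a, \qquad \|e - 1\| \ls \tau^\al ,
\end{equation}
where $e = -2i r'_n(f)$. We have $\ov L^\be \ze_j = (\ov L^\be \pa r) \cdot X_j$. The equations with $|\be| \le 1$ express $\la X_j$ as a combination of $\ze_j$ and the $\ov L_i \ze_j$ with smooth coefficients. Scaling multiplies each $L_i$ by $\tau$. So on $B \subset M_\tau$, with $k = k_0 + 2$,
\begin{equation}\label{system}
\ov L^\be v = \tau \sum_{|\ga| \le 1} c_{\be\ga} \ov L^\ga v, \qquad |\be| = k,
\end{equation}
where the $c_{\be\ga}$ are bounded in $C^\infty$.

\begin{lem}\label{weyl}
Let $P(z_*, \ov z_*)$ be any real polynomial that is not pluriharmonic, let $L_j = \pa_{z_j} + iP_{z_j}\pa_x$, and let $k \ge 1$. In the ring $\mathcal D$ of differential operators with polynomial coefficients, the left ideal $\mathcal I$ generated by $L^\be$ and $\ov L^\be$, $|\be| = k$, contains all partial derivatives of some order $N$.
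\end{lem}

\begin{proof}
The radical of the ideal of principal symbols of $\mathcal I$ is closed under Poisson brackets (\cite{Ga}). It contains the symbols of $L_j$ and $\ov L_j$, and some iterated commutator of these fields is a non-zero constant multiple of $\pa_x$. So the characteristic variety of $\mathcal D/\mathcal I$ is the zero section, and $\mathcal D/\mathcal I$ is a vector bundle with a flat connection on $\C^{2n-1}$. Consequently the holomorphic solutions of $\mathcal I$ are entire and form a finite dimensional space, and an operator that annihilates all of them lies in $\mathcal I$. It remains to show that the solutions are polynomials.

The operator $\pa_x$ acts on this space. An eigenfunction with eigenvalue $\mu$ has the form $e^{\mu(x + iP)}A = e^{\mu(x - iP)}A'$, where $A, A'$ are independent of $x$ and are polynomials of degree less than $k$ in $\ov z_*$ and in $z_*$ respectively. As $z_*$ varies, the functions $A'(z_*, \cdot) = e^{2i\mu P(z_*, \cdot)}A(z_*, \cdot)$ stay in a finite dimensional space. But $P(z_*, \cdot)$ runs through infinitely many classes modulo constants, and exponential polynomials with such distinct exponents are linearly independent. Hence $\mu = 0$, and the solutions are polynomials in $x$. Their coefficients are polynomials by descending induction.
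\end{proof}

\begin{lem}\label{doubling}
The integrals of $1/a$ over any two fixed balls with closures in $B$ are comparable, uniformly for small $\tau$.
\end{lem}

\begin{proof}
Let $r_\tau = \tau^{-m} r \circ \pi_\tau$. For $q \in B \subset M_\tau$ put $\ell_q(z) = -2i\,\pa r_\tau(q) \cdot (z - q)$, and let $I(q, s)$ be the integral of $1/a$ over the box $\{|z_* - q_*| < s, \ |\Re \ell_q| < s^2\}$. By a chain argument, it suffices to show that $I(q, 2s) \le C_0 I(q, s)$ whenever $s \le c_0 \dist(q, \pa B)$, for a small $c_0$ and a large $C_0$.

For fixed $\tau$, the ratio $I(q, 2s)/I(q, s)$ tends uniformly to $2^{2n}$ as $s \to 0$. If the inequality fails along a sequence $\tau \to 0$, choose a box where the ratio equals $C_0$ and $s/\dist(q, \pa B)$ is least. The inequality then holds for the nearby boxes of size $s/2$, and so $I(q, 3s) \ls I(q, s)$.

Apply the map $z \mapsto ((z_* - q_*)/s, \ell_q/s^2)$. Along a subsequence, the hypersurfaces converge to a hypersurface $\Im z_n = P_1(z_*, \ov z_*)$, which is either an affine image of $M_0$ or a quadric with non-zero Levi form. By \eqref{zeta}, the normalized functions $v$ converge weakly on the box of size $3$ to a positive measure. By \eqref{system} it is annihilated by the $\ov L^\be$ with $|\be| = k$, and, being real, also by the $L^\be$. By lemma \ref{weyl} it is a polynomial. Up to polynomial changes of coordinates of degree at most two that are affine in $z_*$, only finitely many $P_1$ occur. So the degree of this polynomial is bounded independently of $C_0$. It is non-negative, and its integrals over the boxes of sizes $2$ and $1$ have ratio $C_0$. This is impossible if $C_0$ is large.
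\end{proof}

Let $\mu(\tau)$ be one of these integrals. The lemma gives $\mu(\kappa\tau) \approx \mu(\tau)$ for $\kappa$ near $1$, and hence $\tau^C \ls \mu(\tau) \ls \tau^{-C}$.

By Lewy's theorem, CR functions on $B \subset M_\tau$ extend to one side $W_\tau$ of $M_\tau$, in a neighbourhood of the centre of $B$ that is independent of $\tau$. It does not matter which side this is. Call a CR function on the cone {\it tempered} if its extensions are bounded by $C(\tau \dist(\cdot, M_\tau))^{-C}$. We use the following standard facts about boundary values (see \cite[Chapters II, VII, VIII]{BER}); their proofs are uniform in $\tau$.
\begin{enumerate}
\item[(i)] A CR function that is $O(\tau^{-C})$ on $B$, as a distribution of fixed order, is tempered.
\item[(ii)] On a smaller ball, a tempered function satisfies such a bound. After multiplication by a cut-off function supported there, its Fourier transform is $O(\tau^{-C}|\xi|^{-s})$, for every $s$, outside a fixed closed cone $\Gamma$ with $\Gamma \cap (-\Gamma) = \{0\}$.
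\end{enumerate}
By (i), \eqref{zeta} and the expression for $\la X_j$, the entries of $f$ and of the $X_j$ are tempered. We now replace $B$ by the ball in (ii). Let $\mathcal T$ be the algebra generated by the tempered functions and the functions that are smooth on $M$ near $0$. It is stable under the $L_i$, and it contains the $\ze_j$.

Let $\Pi$ be a smooth Fourier truncation to frequencies $|\xi| \ls \Lambda = \tau^{-\ep}$, where $\ep > 0$, and let $\chi \in C^\infty_c(B)$ be real. A multiplier of order zero that equals $1$ on $\Gamma$ and $0$ on $-\Gamma$ is bounded on $C^\al$. So (ii) gives, for $v_1, v_2 \in \mathcal T$,
\begin{equation}\label{high}
\|(1 - \Pi)\chi v_1\|_{C^\al} \ls \|\chi(v_1 - \ov v_2)\|_{C^\al} + O(\tau^\infty).
\end{equation}

\begin{lem}\label{gain}
Let $v_1, v_2 \in \mathcal T$, $0 < c < 1$ and $A = A(\tau) \gtrsim \tau^C$. If $\|v_1\| \ls A$ and $\|v_1 - \ov v_2\| \ls \tau^c A$, then there are polynomials $T_\tau$ of bounded degree with $\|v_1 - T_\tau\| \ls \tau^{c/2} A$.
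\end{lem}

\begin{proof}
The fields $\ov L_j$ act only on the smooth factors in an element of $\mathcal T$, and after scaling each of them produces a factor $\tau$. So if $k$ is large, $\ov L^\be v_1$ and $\ov L^\be v_2$ are $O(\tau A)$ for $|\be| = k$, as distributions of fixed order. The fields of $M_\tau$ and $M_0$ differ by $O(\tau)$. Hence, for the fields of $M_0$, both $\ov L^\be v_1$ and $L^\be v_1$ are $O(\tau^c A)$ in the same sense. By lemma \ref{weyl}, so are all derivatives of $v_1$ of some order $N$. Therefore $v_1 - T_\tau = O(\tau^c A)$ in this sense, for polynomials $T_\tau = O(A)$ of degree less than $N$.

It follows that $\|\Pi\chi(v_1 - T_\tau)\|_{C^\al} \ls \Lambda^C \tau^c A$. Also $(1 - \Pi)\chi T_\tau = O(\tau^\infty A)$, and \eqref{high} controls the remaining term. Now take $\ep$ small.
\end{proof}

We shall also use an observation familiar from Campanato's theory. Suppose that $\|g - T_\tau\| \ls \tau^s$ for polynomials $T_\tau$ of bounded degree, where $s > 0$ is not an integer. Then $T_{\kappa\tau} - T_\tau \circ \pi_\kappa = O(\tau^s)$ for $\kappa$ near $1$. Summing a geometric series for each coefficient gives one polynomial $T$ on $M$, of weighted degree less than $s$, with $\|g - T\| \ls \tau^s$.

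In the next statement $\phi$, $\phi^l$ and $\theta^l$ are attached to $M'$ at $0$, and $g^l = \phi^l \circ f$.

\begin{prop}\label{cone}
{\rm (a)} There is a constant $v_0$ with $\|v - v_0\| \ls \tau^{\al/4}$.

{\rm (b)} If $v_0 \ne 0$, there is a vector $G$ of formal power series in $z$, with $G(0) = 0$, whose components generate an ideal of finite codimension and whose truncations $G^k$ satisfy
\[
|g^l(z) - G^k(z)| \ls |z|^{k+1} \quad \text{for } z \in D, \ |z| \le 3d(z),
\]
whenever $\al l \ge k + 1$.
\end{prop}

\begin{proof}
(a) By \eqref{zeta}, $\|\chi(v - \ov v)\|_{C^\al} \ls \tau^\al \|\chi v\|_{C^\al}$. This term can be absorbed in \eqref{high}, and we get $\|v\| \ls \tau^{-\al/4}\mu(\tau)$. Lemma \ref{gain} then gives $\|v - T_\tau\| \ls \tau^{\al/4}\mu(\tau)$. Let $|T|$ denote the largest modulus of a coefficient of $T$. By lemma \ref{doubling}, $|T_\tau| \approx \mu(\tau)$. So $|T_{\kappa\tau}| \le (1 + C\tau^{\al/4})|T_\tau|$ for $\kappa \le 1$ near $1$. Thus $\mu$ is bounded, and the observation above proves (a).

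(b) The mapping $f$ pulls the field $L'_j$ of $M'$ back to $X_j - (\ze_j/\ze_n)X_n$. This is a combination of the $L_i$ with coefficients in $v^{-1}\mathcal T$. Hence $v^N \theta^l(f) \in \mathcal T$ for some $N = N(l)$. Suppose that $\|g^l - T\| \ls \tau^s$ for a polynomial $T$, with $s \le \al l$; this holds for $s = 0$. Put
\[
v_1 = g^l - T, \qquad v_2 = (v/v_0)^N \big( \theta^l(f) - \ov T \big).
\]
By (a) and \eqref{theta}, $\|v_1 - \ov v_2\| \ls \tau^{s + \al/4}$. Lemma \ref{gain} and the observation after it improve $s$ by $\al/9$. After finitely many steps we reach $s = \al l$. Since $\|g^l - g^{l+1}\| \ls \tau^{\al l}$, the resulting polynomials converge to a formal series on $M$ as $l \to \infty$. This series is formally CR because the $g^l$ are CR. So it is the restriction of a series $G$ in $z$, and $\|g^l - G^l\| \ls \tau^{\al l}$.

Apply the two constants theorem to $(g^l - G^l) \circ \pi_\tau$ on the part of $\pi_\tau^{-1}(D)$ in a large fixed ball. It gives the bound $O(\tau^{cl})$, with $c$ independent of $l$, on a given compact subset of $\{\Im z_n > P\}$. We may choose this subset to contain $\pi_\tau^{-1}(z)$ for all $z \in D$ with $|z| = \tau^m \le 3d(z)$. This proves the stated estimate for large $l$. It follows for $\al l \ge k + 1$ because $|f(z)| \ls |z|^\al$.

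It remains to prove finite codimension. First, the component $G_0$ is not zero. Otherwise $g^l_0$ would be $O(\tau^{\al l})$ near a fixed point of $W_\tau$, where $X_n = O(\tau^{-C})$ with $C$ independent of $l$. For large $l$ this contradicts
\[
X_n g^l_0 = (\pa \phi^l_0/\pa w_n)(f) \to (\pa\phi_0/\pa w_n)(0) \ne 0.
\]
Next, $\phi_0(w)$ is a unit times $r'(w, 0)$, and hence a unit times $w_n - Q'(w_*, 0)$. In the ring of formal functions on $M'$ the latter equals $Q'(w_*, \ov w) - Q'(w_*, 0)$. So $\phi_0$ lies in the ideal generated by $\ov\phi$. This ring is finite over its subring $\C[[\phi, \ov\phi]]$, so the Cayley--Hamilton theorem gives a formal identity $\phi_0^N = \sum \ov\phi_\be A_\be(\phi, \ov\phi)$ on $M'$. Truncating it and composing with $f$, we get
\[
G_0^N = \sum \ov G_\be\, A_\be(G, \ov G) \quad \text{formally on } M.
\]
If $G$ vanished on a non-constant formal curve $\ga(t)$, then $G_0(z_*, Q(z_*, \ov\ga(t))) = 0$. By \eqref{ess}, the map $(z_*, t) \mapsto (z_*, Q(z_*, \ov\ga(t)))$ has non-zero Jacobian. This would force $G_0 = 0$.
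\end{proof}

\subsection{Levi nondegenerate points}

\begin{prop}\label{nondeg}
We have $u \not\equiv 0$. If $q \in M$ and $\la(q) \ne 0$, then $f$ is smooth up to $M$ near $q$ and $u(q) \ne 0$. For every $\ep > 0$, $|a(q)| \ls |\la(q)|^{-\ep}$ for such $q$ in a neighbourhood of $0$.
\end{prop}

\begin{proof}
Let $\la(q) \ne 0$; such points are dense by lemma \ref{disc}(b). If the Levi form of $D$ at $q$ has a negative eigenvalue, then $f$ extends holomorphically across $q$. Otherwise $D$ is strongly pseudoconvex at $q$. In that case, with $\la_q = |\la(q)|$, the Levi polynomial of $r + Cr^2/\la_q$ gives a pluriharmonic function $\ell$ such that $\ell(q) = 0$, $|\nabla\ell(q)| \ls 1$ and
\[
\ell \gtrsim d + \la_q |z - q|^2 \quad \text{on } \ov D \cap B(q, c\la_q^2).
\]
For $s = c'\la_q^5$, the cap $D \cap \{\ell < s\}$ in this ball stays away from its boundary sphere.

\medskip\noindent
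{\it Step 1: $u \not\equiv 0$.} Otherwise the fibres of $f$ have positive dimension everywhere. In the strongly pseudoconvex case, the minimum principle for $\ell$ shows that every fibre meeting the cap accumulates on $M$. In the other case, take an open subset of $M$ near which $f$ has constant rank. The fibres are not everywhere tangent to $M$ there, since $M$ contains no curve. So all the fibres through some open set meet $M$. In both cases $f$ maps an open subset of $D$ into $M'$. As $M'$ contains no curve, $f$ is constant, a contradiction.

\medskip\noindent
{\it Step 2: $u \in L^2$ near a strongly pseudoconvex point $q$.} In this step let $r$ be strictly plurisubharmonic, and put $Yg = \det D(f_*, g)$. The fields $Y$ and $Y_1 = 2\Im(\ov u Y)$ are divergence free, and $Y_1\rho = |u|^2$. Hence
\begin{equation}\label{flux}
\int \chi\, \Phi'(\rho)|u|^2 = -\int \Phi(\rho)\, Y_1\chi
\end{equation}
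whenever $\chi\Phi(\rho)$ has compact support in $D$. Let $I(\de)$ be the integral of $|u|^2 + \de^2|Y|^2$ over the part of $\{\de \le |\rho| \le 2\de\}$ in a neighbourhood of $q$. By proposition \ref{holder}, $I(\de) \ls \de^\kappa$ for some real $\kappa$. We show that if $\kappa < 1/2$, then $\kappa$ can be increased by $\ep/2$ in a smaller neighbourhood, where $\ep = 1/(8n)$.

Let $\vartheta \ge 0$ be a cut-off function for $\{1 \le |t| \le 2\}$ that vanishes near $0$. Use \eqref{flux} with $\Phi' = \vartheta(\cdot/\de)$ and a cut-off function for $\{d \ge \de^\ep\}$. It shows that this set contributes only $O(\de^{3/4})$ to $I(\de)$. So for a fixed cut-off function $\chi$ near $q$,
\[
\de^2 \int \chi\vartheta(\rho/\de)|Y|^2 \ls \de^2 \int \chi\vartheta(\rho/\de)\, Y\ov Y r = \de^2 \int r\, Y\ov Y\big(\chi\vartheta(\rho/\de)\big) \ls \de^{\kappa + \ep}.
\]
Now shrink the support of $\chi$, and let $J(\de) = \de^{-1}\int \chi\vartheta(\rho/\de)|u|^2$. The difference $J(\de) - J(2\de)$ has the form \eqref{flux}, with $\Phi$ bounded and supported where $|\rho| \approx \de$. By the Cauchy--Schwarz inequality it is $O(\de^{\kappa + \ep/2 - 1})$. Summing over dyadic scales gives the improvement. Eventually $\kappa \ge 1/2$, and so $u$ and $\rho Y$ are in $L^2$ near $q$.

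\medskip\noindent
{\it Step 3: $u$ and $uf$ are smooth near $q$.} We argue as in \cite{Be}. Let $D_0 \subset D$ be a small strongly pseudoconvex domain that coincides with $D$ near $q$, and let $\chi$ be a cut-off function with small support, equal to $1$ near $q$. For a holomorphic polynomial $H$, choose a smooth $\Phi(w)$ that vanishes on $M'$ and for which $E = H - \pa\Phi/\pa w_n$ is flat on $M'$. Then
\[
uH(f) = Y(\chi\Phi(f)) + \big[ \chi u E(f) - \Phi(f) Y\chi + (1 - \chi)uH(f) \big].
\]
The bracket is in $L^2(D_0)$, and it is smooth up to $M$ near $q$ by proposition \ref{holder}. Cut $\Phi$ off where $|r'| \ls \de$ and let $\de \to 0$. By step 2, this exhibits the first term as an $L^2$ limit of functions $Yg$ with $g \in C^\infty_c(D_0)$. So it is orthogonal to the Bergman space, and $uH(f)$ is the Bergman projection of the bracket. It is smooth near $q$ by Kohn's local regularity theorem (\cite{FK}).

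\medskip\noindent
{\it Step 4: $u(q) \ne 0$.} In both cases $u$ is now smooth near $q$, and $f$ is smooth where $u \ne 0$. The zero set of $u$ in $M$ is nowhere dense. If it contains $q$, some ball in $M \cap \{u \ne 0\}$ has a zero $q_1$ of $u$ on its boundary, with $q_1$ near $q$. At $q_1$ we have $m = 2$. The part of lowest weight of a defining function of the ball takes both signs, so the ball contains a regular cone at $q_1$. By proposition \ref{cone}(a), $|a| \gtrsim 1$ along a curve that tends to $q_1$. By \eqref{basic}, $|u| \gtrsim 1$ on this curve, a contradiction.

\medskip\noindent
{\it Step 5: the bound for $a$.} If there is a negative eigenvalue, there is an analytic disc in $\ov D$, centred at $q$, on whose boundary $d \gtrsim \la_q^3$. The maximum principle for $-\log R$ on its inward translates gives $R \gtrsim \la_q^3$ at $q + ite_n$. So $|a(q)| \ls \la_q^{-3\ep}$ by proposition \ref{holder}. In the strongly pseudoconvex case, $|\rho| \ls s^{1 - \ep}$ on the cap. Let $y$ be as in the proof of that proposition. Then $y \circ f - Cs^{-\ep}\ell$ is plurisubharmonic on each level set of $f_*$, and it is non-positive on the boundary of the cap. Hence $|\rho| \ls s^{-\ep}\ell$ on the cap, and $|a(q)| \ls \la_q^{-5\ep}$.
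\end{proof}

\subsection{Countability of $f^{-1}(0)$}

\begin{prop}\label{count}
The set $E = \{q \in M : f(q) = 0\}$ is countable near $0$.
\end{prop}

\begin{proof}
By proposition \ref{nondeg} there is a regular cone at each $q \in E$, and on it $|a| \ls \tau^{-\ep}$ for every $\ep > 0$. So $v_0 \ne 0$, and proposition \ref{cone}(b) applies at $q$. The functions $g^l$ are the same for all $q \in E$. Thus each $q \in E$ has integers $k, C$ and a polynomial map $G_q$ of degree at most $k$, with $G_q(q) = 0$, such that for $|z - q| \le 1/C$,
\begin{align*}
|G_q(z)| &\ge |z - q|^k/C, \\
|g^l(z) - G_q(z)| &\le C|z - q|^{k+1} \quad \text{if } z \in D \text{ and } |z - q| \le 2d(z).
\end{align*}
Here $l = \lceil (k+1)/\al \rceil$. If $E$ is uncountable, then uncountably many of its points have the same $k$ and $C$. Among them are pairs $q_1, q_2$ at arbitrarily small distances $s > 0$. Their approach regions share a ball whose radius and distance from $q_2$ are comparable to $s$. On this ball $|G_{q_1} - G_{q_2}| \ls s^{k+1}$. Since the degrees are bounded, the same estimate holds at $q_2$. Hence $s^k \ls |G_{q_1}(q_2)| \ls s^{k+1}$, which is absurd.
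\end{proof}

\subsection{Properness and the inverse correspondence}
If $f$ extends holomorphically across $0$, then it is a finite transversal germ by lemma \ref{hopf}, and theorem \ref{proper} is clear. Assume that it does not extend.

\begin{lem}\label{ext}
Suppose that $f$ maps an open set $W \subset D$ properly onto a domain $W'$, that $q \in M \cap \ov W$, and that all holomorphic functions on $W'$ extend to a fixed neighbourhood of $f(q)$. Then $f$ extends holomorphically across $q$.
\end{lem}

\begin{proof}
Let $g$ be holomorphic on $D$. The symmetric functions of $g$ on the fibres of $W \to W'$ extend. By the closed graph theorem, they are bounded near $f(q)$ in terms of their size on a fixed compact subset of $W'$. The resulting monic equation for $g$ holds, by the identity theorem, on a fixed one-sided neighbourhood $D_1$ of $q$. So $\sup_{D_1}|g| \ls \sup_{D_2}|g|$ for a fixed $D_2 \Subset D$. Apply this to all derivatives of $f$ and use Cauchy's estimates.
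\end{proof}

The positive dimensional part of $f^{-1}(0) \cap D$ is a closed analytic set in the complement of $E$. By Shiffman's theorem its closure is analytic near $0$. If this closure contained $0$, it would contain a disc through $0$ with boundary in $D$. The maximum principle for $-\log R$ on the translates of this disc would then extend $f$ across $0$. So $f^{-1}(0) \cap \ov D$ is countable near $0$, and there are arbitrarily small balls $U$ about $0$ whose boundaries miss it.

Let $U'$ be a ball about $0$ that misses $f(\ov D \cap \pa U)$. Over each component of $U' \setminus M'$, the map $f|_{D \cap U}$ is proper. By Tr\'epreau's theorem and lemma \ref{ext}, the preimage of one of the two components does not accumulate at $0$. Choosing the sign of $w_n$ and taking $U$ smaller, we get $f(D \cap U) \subset \ov{D'}$, where $D' = \{r' < 0\}$.

In fact no $z_1 \in D$ near $0$ is mapped into $M'$. Otherwise take a small disc about $z_1$ on whose boundary $u \ne 0$. Its image lies in $\ov{D'}$ and has its boundary in $D'$. By the continuity principle, holomorphic functions on $D' \cap U'$ extend across $f(z_1)$. So near $z_1$ each coordinate $z_j$ satisfies a monic equation whose coefficients are holomorphic functions of $f$. Then $f$ is finite at $z_1$, and hence open there, a contradiction. Shrinking again, we obtain a proper mapping
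\[
f : \Om = D \cap U \cap f^{-1}(U') \to \Om' = D' \cap U'
\]
of some degree $N$.

Let $F = \{F_1, \ldots, F_N\}$ be its inverse, and let $\mathbf s$ be the vector of power sums $\sum_k F_k^\ga$, $|\ga| \le N$. We recall that, on bounded sets, an unordered $N$-tuple is a H\"older continuous function of its power sums, with an exponent that depends only on $N$ and the dimension. Define $R'$ from $\mathbf s$ as $R$ was defined from $f$, and let $\psi' \approx R'^\eta$ be given by lemma \ref{psh}. Hopf's lemma for $\psi' \circ f$ gives $d(z) \ls R'(f(z))^\eta$ when $f(z)$ is near $0$.

Fix $w$ near $0$ with $\de = R'(w)$ small. Take a ball $B_1 \subset D' \cap B(w, \de/2)$ whose radius and distance to $M'$ are comparable to $\de$. On $f^{-1}(B_1)$ we have $\de^C \ls d \ls \de^\eta$. So the holomorphic function $J = \prod_k u(F_k)$ is at most $\de^{-C}$ in modulus on $B_1$. Since $\int_{B_1} \sum |u(F_k)|^{-2}$ is at most the volume of $\Om$, we have $|J| \ge \de^C$ somewhere in $\frac14 B_1$. By Jensen's formula, the zero set of $J$ in $\frac12 B_1$ has volume $O(\de^{2n-2}\log(1/\de))$. By Lelong's lower bound for volumes, at least half of the points of $\frac14 B_1$ are at distance at least $\de/\log(1/\de)$ from it.

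The branches $F_k$ are single valued on balls of that radius about these points. There lemma \ref{disc}(a) gives $\de|D\mathbf s| \ls \de^c$. The mean value inequality for $\log |D\mathbf s|$ on $B(w, \de/2)$ now gives
\[
|D\mathbf s(w)| \ls \de^{c-1} \le \dist(w, M')^{c-1}.
\]
So $\mathbf s$ and $F$ are H\"older continuous up to $M'$. In particular the fibres over $M'$ are finite, and we can shrink $U$ so that the fibre over $0$ is $\{0\}$. This proves theorem \ref{proper}. \qed

\section{Proof of theorem \ref{main}}

Let $f : \Om \to \Om'$ be as in theorem \ref{proper}, and let $\al$ be a H\"older exponent for both $f$ and $F$. In this section $y$ denotes $-r'$, and also $-\rho$. By proposition \ref{holder}, near $0$,
\begin{equation}\label{dist}
y \ls d^{1 - \al/2}, \qquad d \ls y^\al, \qquad |Df| \ls d^{\al - 1} \ls y^{\al/2 - 1}.
\end{equation}
For $q \in M$ near $0$ and small $s$, the image of $D \cap B(q, s)$ contains $D' \cap B(f(q), s^C)$. Hence
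\begin{equation}\label{vol}
\int_{D \cap B(q, s)} |u|^2 \gtrsim s^C .
\end{equation}

Call $q \in M$ {\it good} if $\la'(f(q)) \ne 0$. By proposition \ref{nondeg}, every point with $\la(q) \ne 0$ is good. {\it Near a good point, $f$ is smooth up to $M$ and $a > 0$.} Indeed, if the Levi form of $D'$ at $f(q)$ has a negative eigenvalue, then lemma \ref{ext} applies. Otherwise $D'$ is strongly pseudoconvex at $f(q)$. Its proper preimage $D$ is then pseudoconvex near $q$, and the theorem of Bell--Catlin applies. That $a \ne 0$ follows from \eqref{vol} and lemma \ref{hopf}.

A {\it slice} of $D'$ is a set $\Sigma = \{t \in \C : |t| < t_0, \ (b, t) \in D'\}$ with $|b|$ small compared with $t_0$. Its {\it arc} is the part of its boundary on $M'$. Slices of $D$ are defined in the same way. After generic linear changes $z_* \mapsto z_* + z_n b_0$ and $w_* \mapsto w_* + w_n b_0'$, lemma \ref{disc}(b) and Rolle's theorem show that $\la$ and $\la'$ have finitely many zeros on each arc.

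\subsection{Reflection along slices}

\begin{lem}\label{pl}
Let $v$ be continuous on a slice $\Sigma$ of $D'$, with $v \le Ay^{\al/2 - 1}$ and $\Delta v \ge -e$, where $\|e\|_{L^2} \le A$. Let $0 \le \kappa < 1$, and let $t_1$ be a point of the arc with $|t_1| < t_0/4$. Suppose that $\limsup v \le A|t - t_1|^\kappa$ at all but finitely many points $t$ of the arc. Then $v \ls A|t - t_1|^\kappa$ for $|t| < t_0/2$, uniformly in the slice.
\end{lem}

\begin{proof}
The logarithmic potential of $e$ is in every H\"older class of exponent less than $1$, so we may assume $e = 0$. Extend $(v - CA)^+$ by zero. It is subharmonic in $\{|t| < t_0\}$ off the exceptional points. By the mean value inequality, it is $O(|t - t'|^{\al/2 - 1})$ near an exceptional point $t'$. By the Phragm\'en--Lindel\"of principle it is bounded there. So it is subharmonic in the whole disc, and the mean value inequality bounds it by $CA$ for $|t| \le 3t_0/4$. The maximum principle and the H\"older estimate for the Dirichlet problem finish the proof.
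\end{proof}

Choose a smooth function $S(w)$ with $S = \ov w_n$ on $M'$ and $\pa S/\pa \ov w_n$ flat on $M'$. Put $\xi_j = \pa(S \circ f)/\pa z_j$. We have $S - \ov w_n = (-2i + o(1))r'$. So at good points
\begin{equation}\label{xi}
\xi_j/\xi_n = r_j/r_n, \qquad \xi = a\,\big( (0, \ldots, 0, 1) + o(1) \big),
\end{equation}
where $o(1)$ tends to zero at the origin. Below it is enough to consider slices that are not contained in the set of critical values of $f$, because these slices are dense. The critical values in such a slice are isolated, and they are removable for the continuous functions that we consider.

\begin{prop}\label{lower}
We have $\Re \xi_n \gtrsim y$ near $0$.
\end{prop}

\begin{proof}
Regard the $F_k$ as functions of $t \in \Sigma$. Let $Q$ be a disc about $t$ whose radius is a small fixed multiple of $y = y(t)$. The function $\sum |F_k|^2$ is subharmonic and of class $C^\al$, so
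\begin{equation}\label{area}
\int_Q \sum |F_k'|^2 \ls y^\al .
\end{equation}
In particular $e = y\sum(1 + |F_k'|)$ is bounded in $L^2(\Sigma)$. Each derivative of $f$ is $O(y^{-C})$. Hence, by the choice of $S$, $\Delta(\xi \circ F_k) = O(y^\infty)\,e$.

The function $|\xi| - 2\Re \xi_n$ is convex in $\xi$, and it is negative at good points by \eqref{xi}. By \eqref{dist}, lemma \ref{pl} applies to its maximum over the fibres. This gives
\[
|\xi| \le 2\Re \xi_n + Cy^{1 - \al/4}.
\]
On the other hand, the chain rule gives $\xi(F_k) \cdot F_k' = \pa S/\pa w_n$, which is close to $1$. So by \eqref{area}, $\min_k |\xi(F_k)| \gtrsim y^{1 - \al/2}$ on half of $Q$. Thus the mean of $\min_k \Re \xi_n(F_k)$ over $Q$ is at least $cy^{1 - \al/2}$ when $y$ is small. The Laplacian of this function is at most $O(y^\infty)\,e$, so a bound of the same form holds at the centre of $Q$.
\end{proof}

Let $\mathcal B$ be the algebra of functions on $D$ near $0$ that is generated by $1/\xi_n$, by the holomorphic functions that are $O(d^{-C})$, and by the functions $\Phi \circ f$ with $\Phi$ smooth and $\pa\Phi/\pa\ov w_n$ flat on $M'$. It is stable under the $\pa/\pa z_j$. Let $\ov X$ be the pull-back of $\pa/\pa \ov w_n$ to $\{u \ne 0\}$. Every $g \in \mathcal B$ satisfies
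\begin{equation}\label{B}
g = O(y^{-C}), \qquad \ov X g = O(y^\infty).
\end{equation}
Put $\tilde L_j = \pa/\pa z_j - (\xi_j/\xi_n)\pa/\pa z_n$ and $\tilde\Theta_\be = \tilde L^\be z_n \in \mathcal B$, with the factors in any fixed order. On the good part of $M$, the field $\tilde L_j$ equals the tangential field $L_j$ by \eqref{xi}. So $\tilde\Theta_\be = \Theta_\be$ there.

\begin{prop}\label{reflect}
There are $\kappa \in (0, \al/2)$ and a neighbourhood of $0$, both independent of $\be$, in which $|\tilde\Theta_\be - \Theta_\be| \le C_\be\, y^\kappa$.
\end{prop}

\begin{proof}
Let $\tilde s$ be a power sum of the tuple $\{(F_k, \tilde\Theta_\be(F_k))\}$, and let $s \in C^\al$ be the same sum formed with $\Theta_\be$. On a slice, $\ov\pa \tilde s$ is bounded by \eqref{B}. So its Cauchy transform $T$ is bounded in $C^\al$, and $\tilde s - T$ is holomorphic and $O(y^{-C})$. Off the zeros of $\la'$, its boundary values are those of $s - T$.

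Lemma \ref{pl}, applied to $\log^+|\tilde s - T|$, shows that $\tilde s - T$ is uniformly bounded. Applied again to $|\tilde s - T - (s - T)(t_1)|$, it gives $|\tilde s - s| \ls y^\al$. So the tuples formed with $\tilde\Theta_\be$ and with $\Theta_\be$ are within $O(y^\kappa)$ of each other. Since $\Theta_\be$ is Lipschitz, the proposition follows.
\end{proof}

\subsection{Localizing the integration by parts}

\begin{lem}\label{stokes}
Let $t : Z \to \Sigma$ be a proper holomorphic map from a Riemann surface onto a slice. Suppose that over the complement of finitely many points $t_j$ of the arc, $Z$ has a smooth border to which $t$ extends smoothly. Let $\omega$ be a $(1, 0)$-form that is smooth up to this border and vanishes near $|t| = t_0$. If $\omega \wedge d\ov t$ and $d\omega$ are integrable on $Z$, and $\omega$ is integrable on the border, then Stokes' formula holds for $\omega$.
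\end{lem}

\begin{proof}
Multiply $\omega$ by the uniformly bounded holomorphic function $\prod (t - t_j)/(t - t_j + i\ep)$, and cut it off in discs of radius $s$ about the $t_j$. The error is at most $C_\ep$ times the integral of $|\omega \wedge d\ov t|$ over the preimages of these discs. Let $s \to 0$ and then $\ep \to 0$.
\end{proof}

Let $d\sigma$ be Lebesgue measure in the coordinates $(z_*, x)$ on $M$, and let $d\sigma'$ be the analogous measure on $M'$. Let $H^2$ be the Hardy space of a small one-sided neighbourhood of $0$. Its norm is the supremum of the $L^2(d\sigma)$ norms of the inward translates.

\begin{lem}\label{hardy}
We have $u \in H^2$.
\end{lem}

\begin{proof}
On a slice of $D'$, the function $\sum \Re \xi_n(F_k)$ is positive, has Laplacian bounded in $L^2$, and is bounded at a fixed interior point. By Fatou's lemma and \eqref{xi}, the integral of $\sum a(F_k)$ over a smaller arc is uniformly bounded. At good points the Jacobian of $f|_M$ is $|u|^2/a$. Hence, near $0$,
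\[
\int_M |u|^2\, d\sigma = \int_{M'} \sum a(F_k)\, d\sigma' < \infty .
\]
Also $u \in L^2(\Om)$, because $f$ has finite degree. By lemma \ref{stokes}, the Cauchy--Pompeiu formula holds for the product of $u$ with a cut-off function on almost every slice of $D$. It bounds the $L^2$ norms of the translates of $u$ by its $L^2$ norms on the slice and on the arc.
\end{proof}

Fix a holomorphic polynomial $H$, and put $V = uH(f) \in H^2$ and $\nu = 1 + i\,\pa\varphi/\pa x$.

\begin{prop}\label{dual}
There are $\ep > 0$ and a neighbourhood of $0$, both independent of $H$, with the following property. For $q \in M$ in this neighbourhood, every $m$, and small $\de > 0$, there is a smooth function $0 \le \chi \le 1$ on $M$, supported in $B(q, \de^\ep)$, such that $\chi \ge 1/2$ on $B(q, \de)$,
\begin{equation}\label{chi}
|\pa^\ga \chi| \le C_\ga\, \de^{-|\ga|}(\chi + \de^m) \quad \text{for all } \ga,
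\end{equation}
and
\begin{equation}\label{duality}
\Big| \int_M \chi^2 g\, \ov{\nu V}\, d\sigma \Big| \ls \de^{-1} \sup_{d \ge \de^2} |g| + \de^m \|g\|_{H^2}
\end{equation}
for all $g \in H^2$ that are smooth up to the good points. The constants do not depend on $q$, $\de$ or $g$.
\end{prop}

\begin{proof}
In this proof $|z - q|$ is the maximum norm, and $\phi, \theta, K$ are attached to $M$. Since $f$ and $F$ are H\"older continuous, there is an integer $A \ge 2$ such that the following holds for small $s$. The set $\ov D \cap \{|z - q| \le 2s^{A^2}\}$ is mapped into $B(f(q), s^A)$, and the component $W$ of $f^{-1}(D' \cap B(f(q), 3s^A))$ adjacent to $q$ lies in $\{|z - q| < s\}$.

Use \eqref{roots} with $l = A^2K$. The polynomials $P_{q,j}$ have at most $nK$ roots in all. So for one of the values $s = \de^{\ep A^{3i}}$, $0 \le i \le nK$, no root has modulus in $[s^{A^2}/2, 2s]$. For each fixed $l \ge A^2K$ and small $\de$, the vector $\phi = \phi^{q,l}$ then satisfies
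\begin{equation}\label{shell}
|\phi| \gtrsim s^{A^2K} \quad \text{on the shell } s^{A^2} \le |z - q| \le s.
\end{equation}
Put $\Lambda = s^{-2A^2K - 1}$. Fix $\ep$ so small that $\Lambda \le \de^{-\kappa}$ for each of the possible values of $s$. Take $l$ so large that $\Lambda s^{l+1} \le \de^m$. Let $\chi$ be the product of $e^{-\Lambda|\phi|^2}$ with a cut-off function that equals $1$ for $|z - q| \le s^{A^2}$ and $0$ for $|z - q| \ge 2s^{A^2}$. On the shell, $e^{-\Lambda|\phi|^2} = O(\de^\infty)$. So $\chi$ has the required pointwise properties.

Define $\tilde\theta \in \mathcal B$ by the sum in \eqref{theta}, with $\tilde\Theta_{\be + \ga}$ in place of $\Theta_{\be + \ga}$. Let $\Psi_1$ be a cut-off function that equals $1$ on $B(f(q), s^A)$ and is supported in $B(f(q), 2s^A)$. Let $\Psi_2$ equal $1$ where $y \le \de$ and $0$ where $y \ge 2\de$. Put
\[
\Phi = \Psi_1(f)\Psi_2(f)\, \ov H\big( \ov f_*, S(f) \big)\, e^{-2\Lambda \phi \cdot \tilde\theta}\, g
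\]
on $W$, and $\Phi = 0$ elsewhere. By \eqref{theta} and proposition \ref{reflect}, the exponential is $O(e^{-2\Lambda|\phi|^2})$ on the support of $\Phi$. At good points of $M$,
\[
\Phi = \chi^2 g\, \ov{H(f)} + O(\de^m|g|).
\]

Near a good point write $S \circ f - \ov f_n = er$. On $M$ we have $\xi_n = er_n$ and $e\, \ov\pa r \wedge d\ov f_* = -d\ov f_n \wedge d\ov f_*$. Therefore, as forms on $M$,
\[
\xi_n\, dz \wedge d\ov f_* = \pm \ov u\, dz_* \wedge d\ov z = c_n\, \ov{\nu u}\, d\sigma, \qquad c_n \ne 0 .
\]
Here $dz$, $dz_*$ and $df_*$ are the exterior products of the differentials of the components. Note also that $\int_\Om |\xi_n u g| \ls \|g\|_{H^2}$, by \eqref{dist} and lemma \ref{hardy}.

By Sard's theorem, almost every curve $\{f_* = b\}$ is smooth, with a smooth border at the good points. The form $df_n/u$ on it is dual to the field $Y$ of the proof of proposition \ref{nondeg}, so it is smooth up to the border. Apply lemma \ref{stokes} to $\Phi\xi_n\, df_n/u$ and integrate over $b$. We get
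\[
\Big| \int_M \Phi\, \ov{\nu u}\, d\sigma \Big| \ls \int_\Om |\ov X(\Phi\xi_n)|\, |u| .
\]
The integrability required by the lemma holds for almost every $b$, by Fubini's theorem and the estimates in this proof. When $\ov X$ falls on $\Psi_2$, we have $y \ge \de$ and hence $d \ge \de^2$; this gives the first term in \eqref{duality}. When it falls on $\Psi_1$, we are in the shell \eqref{shell}. When it falls on an element of $\mathcal B$, we use \eqref{B}. In these two cases the contribution is $O(\de^\infty)\|g\|_{H^2}$.
\end{proof}

\subsection{Smoothness of $uH(f)$}

\begin{prop}\label{smooth}
The function $V$ is smooth up to $M$ in a neighbourhood of $0$ that is independent of $H$.
\end{prop}

\begin{proof}
Fix $q, m, \de, \chi$ as in proposition \ref{dual}, and let $\|\cdot\|$ be the norm of $L^2(d\sigma)$. For $0 < \eta \le \de^3$ put $T_\eta v(z) = v(z + i\eta\nu_0 e_n)$, where $\nu_0 = \nu(q)$. We first show that this translation is almost self-adjoint.

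For $v \in H^2$, Cauchy's formula on slices gives, near $q$ and up to $O(\de^m\|v\|_{H^2})$ in $L^2$,
\[
T_\eta v(z) = \frac{1}{2\pi i} \int \frac{v(z_*, t)}{t - z_n - i\eta\nu_0} \Big( \frac{2i\eta\nu_0}{t - z_n + i\eta\nu_0} \Big)^m dt ,
\]
where the integral is over an arc of fixed size. The part where $|\Re t - x| \ge \de^2$ is an error of the same size. On the rest, for $z$ near the support of $\chi$, we have $t - z_n = \nu_0(\Re t - x)(1 + O(\de^\ep))$. Also $\chi$ changes there by $O(\de(\chi + \de^m))$, by \eqref{chi}. Hence
\begin{equation}\label{conv}
\|\chi T_\eta v - P_\eta(\chi v)\| \ls \de^\ep\|\chi v\| + \de^m\|v\|_{H^2},
\end{equation}
where
\[
P_\eta g(x) = \int g(x + \eta s)\, k_0(s)\, ds, \qquad k_0(s) = \frac{1}{2\pi i(s - i)} \Big( \frac{2i}{s + i} \Big)^m .
\]
Since $k_0(-s) = \ov{k_0(s)}$, the operator $P_\eta$ is bounded and self-adjoint. So for even $k$, the operator $P = (1 - P_\eta)^k$ is bounded and non-negative, and $\|Pg\|^2 \ls \langle Pg, g \rangle$. Iterating \eqref{conv}, we find that $v' = (1 - T_\eta)^k v$ satisfies
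\begin{equation}\label{pos}
\|\chi v'\|^2 \ls \Big| \int \chi^2 v'\, \ov{\nu v}\, d\sigma \Big| + \de^\ep\|\chi v\|^2 + \de^m\|v\|^2_{H^2}.
\end{equation}

Let $J = \lceil m/\ep \rceil$ and $\eta_j = \de^{3 + j/J}$, and let $k$ be a large even number. Define
\[
V_0 = V, \qquad V_j = (1 - T_{\eta_j})^k V_{j-1} \quad (1 \le j \le J).
\]
These functions are bounded in $H^2$. Where $d \ge \de^2$, Cauchy's estimates give $|V_j| \ls \de^{k - 2n}$. So $\int \chi^2 V_j \ov{\nu V}\, d\sigma = O(\de^m)$ by \eqref{duality}.

Next, $V - V_{j-1}$ is a combination of translates $T_\eta V$ with $\eta \ge \eta_{j-1}$. Its derivatives of order $i$ are therefore $O(\eta_{j-1}^{-i-n})$. Also $V_j$ is $(-i\eta_j\nu_0\, \pa/\pa z_n)^k$ applied to an average of translates of $V_{j-1}$, and $\pa/\pa z_n$ acts on boundary values as $\nu^{-1}\pa/\pa x$. Integrating by parts $k$ times gives
\[
\int \chi^2 V_j\, \ov{\nu(V - V_{j-1})}\, d\sigma = O(\de^{k/J - 4n}) = O(\de^m).
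\]
Now \eqref{pos} yields $\|\chi V_j\|^2 \ls \de^\ep\|\chi V_{j-1}\|^2 + \de^m$, and so $\|\chi V_J\|^2 \ls \de^m$.

The derivatives of $V - V_J$ of order $i$ are $O(\de^{-4(i+n)})$. On $M \cap B(q, \de^5)$ this function is therefore within $O(\de^m)$ of its Taylor polynomial of degree $m + 4n$. Thus $V$ is within $O(\de^{m/2})$ of a polynomial of this degree in $L^2(M \cap B(q, \de^5))$, uniformly in $q$ and $\de$. Since $m$ is arbitrary, Campanato's characterization of H\"older spaces shows that $V|_M$ is smooth. A function in $H^2$ with smooth boundary values is smooth up to the boundary (\cite[Chapter VII]{BER}).
\end{proof}

\subsection{Division by $u$}
Let $g$ be a component of $f$. All the functions $ug^k$, $k \ge 0$, are smooth up to $M$ in one neighbourhood of $0$, and $u$ is not flat at $0$ by \eqref{vol}. The division theorem of \cite{BC1} and \cite{DF} now shows that $g$ is smooth. We include a proof, to make clear that pseudoconvexity is not involved.

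We may assume that $u$ vanishes at $0$, to order $K \ge 1$. Then $|\pa_e^K u(z)| \gtrsim 1$ for $z$ near $0$ and $e$ in some open set of unit vectors. Fix $j \ge 1$ and $z \in D$ with $d = d(z)$ small. Put
\[
s = d^{1/(j+1)}, \qquad l = (j+1)^2 + 1, \qquad k = Kl .
\]
Let $A_i(t)$ be the Taylor polynomial of degree $k^2$ of $(ug^i)(z + te)$. Then $A_1^k = A_0^{k-1}A_k + O(|t|^{k^2 + 1})$. The polynomial $A_0$ has at most $K$ zeros near $0$, and for $|t| \le s$ we have $|A_0| \gtrsim \varrho^K$ at distance at least $\varrho$ from them, where $\varrho \le 1$. Outside the discs of radius $s^l$ about these zeros, it follows that $|A_1/A_0| \ls 1/s$ for $|t| \le s$.

Apply Cauchy's formula on a disc of radius between $s/2$ and $s$ from which these small discs have been removed. It gives $A_1/A_0 = g_0 + g_1$, where $g_0$ is holomorphic and $O(1/s)$ for $|t| \le s/4$, and $|g_1| \ls s^{l-1}/\varrho$ at distance $\varrho \ge 2s^l$ from the zeros. Choose a circle about $0$, of radius between $d/4$ and $d/2$, whose distance from the zeros is at least $cd$. On it,
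\[
|g(z + te) - g_0(t)| \ls d^{k^2 + 1 - K} + s^{l-1}/d \ls d^j .
\]
Hence $|\pa_e^j g(z)| \ls s^{-j-1} = 1/d$. Since $e$ ranges over an open set, every derivative of $g$ is $O(1/d)$. So $g$ is smooth up to $M$. Transversality and finite multiplicity follow from lemma \ref{hopf}, and theorem \ref{main} is proved. \qed

\begin{proof}[Proof of corollary \ref{rigid}]
The Levi nondegenerate case is proposition \ref{nondeg}. Suppose that $f$ is injective near $p$. By Sard's theorem there are points of $M'$ near $p'$ over which $u \ne 0$. Such a point has exactly $N$ preimages in $M$, so $N = 1$. Then $F$ is a continuous CR mapping near $p'$, and it is smooth by theorem \ref{main}.
\end{proof}

\end{document}
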